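# Partition theorems for vector spaces with forms

Claude

*Autonomous unpublished manuscript*

**Abstract**

The Graham–Leeb–Rothschild theorem has two natural polynomial extensions, one in finite codimension and one in finite dimension. We prove the first in every degree. The second fails however many colours are tolerated, apart from one exceptional case, which we prove. Hence the infinite symplectic, orthogonal and unitary groups over finite fields have non-metrizable universal minimal flows.

**Annotated Content**

0 Introduction

1 Basic definitions

2 Proof of the partition theorem in finite codimension

3 Points of symplectic spaces

4 The main theorem

Classification: Primary 05D10, Secondary 03C35, 37B05, 51A50

## 0: Introduction

Fix a finite field $\mathbb F_q$ and one of the following kinds of form: homogeneous of a given degree $d\ge2$, Hermitian, or alternating bilinear. Let $A$ be a non-zero finite-dimensional space with a form of this kind, and assume that $A$ is not a one-dimensional alternating space with $q$ odd. Our main result (4.5) is that for every $t$ there are a space $B$ and a number $c$ with the following property. In *every* space $C$, the copies of $A$ can be coloured with $c$ colours so that each copy of $B$ receives more than $t$ colours. In the excluded case the opposite holds, and there is a partition theorem with a single colour (3.4). This determines which formed spaces have finite Ramsey degree.

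Consequently no $\omega$-categorical expansion of an infinite classical space over a finite field has the Ramsey property (4.6).

A second theorem (2.4) treats subspaces of bounded *codimension*, each equipped with an arbitrary form. Here the partition theorem is true in every degree. It contains both the Graham–Leeb–Rothschild theorem and the linear-algebraic version of the polynomial Hales–Jewett theorem. In degree two it gives a canonical partition theorem for Lagrangian subspaces (2.5).

We turn to the background. Bergelson and Leibman [BL99] proved the polynomial Hales–Jewett theorem. Shelah [Sh:679] gave a finitary proof and a version for colourings of combinatorial subspaces, which he compared with the theorem of Graham, Leeb and Rothschild [GLR72]. We ask what happens for actual linear subspaces. Without forms, duality makes finite dimension and finite codimension equivalent. With forms they turn out to be very different.

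The finite-dimensional question also belongs to structural Ramsey theory. By [KPT05], [MNT16] and [Zu16], finite Ramsey degrees correspond to metrizable universal minimal flows. It was asked whether every $\omega$-categorical structure has an $\omega$-categorical Ramsey expansion (see [BPT13], [MNT16]). Evans, Hubička and Nešetřil [EHN19] gave counterexamples built from Hrushovski's sparse graphs. As far as we know, the question remained open for the classical spaces.

It is easy, and not new, that one colour cannot always be attained. Over $\mathbb F_2$, for instance, colour a vector of a symplectic space by the value of a quadratic form polarizing to the given form. (We recall that the failure of the Ramsey property for symplectic spaces is the subject of a recent note of Ivanov and Jaffar.) Such an example is neutralized by adding the quadratic form to the structure. We show that no finite amount of added structure suffices.

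The colourings are lifts of the form from $\mathbb F_p$ to $\mathbb Z/p^j$. These are the non-classical polynomials of Tao and Ziegler [TZ12], and 4.2 is a variant of their degree estimates. The new step is 4.4: inside any copy of $B$ we find a sequence along which the lift is $p$-adically analytic, and so cannot be locally constant. Section 2 follows the plan of Spencer's proof [Sp79] of the theorem of [GLR72]. Claim 3.2 is the cyclic argument of Kříž [Kr91], with the form tracked along the way.

The density question of [Sh:679, 3.3(3)] (see [BR26, 6.6]) is not settled here.

**0.1 Notation:**

(a) $\mathbb F=\mathbb F_q$ has characteristic $p$. Spaces are finite-dimensional unless said otherwise.

(b) $[N]=\{1,\dots,N\}$. A $c$-colouring is a function with at most $c$ values.

(c) $v_p$ is the $p$-adic valuation and $\mathbb Z_p$ is the ring of $p$-adic integers.

(d) For vectors $e_i$ and a finite set $X$ of indices, $e_X=\sum_{i\in X}e_i$.

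**0.2 Fact:** Besides Ramsey's theorem and the multidimensional Hales–Jewett theorem (see [GRS90]), we quote the following.

(1) ([BL99]; [Sh:679, 2.5]) For all $d,k,c$ there is $N$ as follows. Let $\mathcal M$ be the family of non-empty subsets of $[N]$ of size at most $d$. For each $c$-colouring of $[k]^{\mathcal M}$ there are a non-empty $\gamma\subseteq[N]$ and $\rho:\{u\in\mathcal M:u\not\subseteq\gamma\}\to[k]$ such that the $k$ extensions of $\rho$ which are constant on $\{u\in\mathcal M:u\subseteq\gamma\}$ have the same colour.

(2) (Strassmann [St28]) A non-zero power series over $\mathbb Q_p$ whose coefficients tend to $0$ has finitely many zeros in $\mathbb Z_p$.

(3) ([Zu16]; also [MNT16]) If $\mathfrak N$ is countable and $\omega$-categorical and $\mathrm{Aut}(\mathfrak N)$ has metrizable universal minimal flow, then $\mathfrak N$ has an $\omega$-categorical expansion whose automorphism group is extremely amenable. This last condition means that every continuous action on a non-empty compact Hausdorff space has a fixed point. By [KPT05] it is the dynamical form of the Ramsey property.

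(4) ([BPT13]) An open subgroup of an extremely amenable group is extremely amenable.

## Section 1: Basic definitions

**1.1 Definition:** (1) A *formed space* is an $\mathbb F$-space $A$ with a form, possibly degenerate, of one of these kinds:

(a) a homogeneous polynomial $P_A\in\mathrm{Sym}^d(A^*)$, for a fixed $d\ge2$ (so $d=2$ gives quadratic forms);

(b) a Hermitian form $h$, when $q$ is a square;

(c) an alternating bilinear form $\omega$.

(2) An *embedding* is an injective linear map which pulls the form of the target back to the form of the source. A *copy* of $A$ is the image of an embedding of $A$.

**1.2 Definition:** The *Ramsey degree* of $A$ is the least $t$, or $\infty$ if there is none, such that the following holds among spaces of the kind of $A$. For all $B$ and $c$ there is $C$ such that, for every $c$-colouring of the copies of $A$ in $C$, some copy of $B$ contains copies of $A$ of at most $t$ colours.

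**1.3 Definition:** (1) A *polynomial functor of degree at most $d$*, where $d\ge1$, is a functor $T$ from $\mathbb F$-spaces to $\mathbb F$-spaces such that $T(0)=0$ and the matrix entries of $T(\varphi)$ are polynomials of degree at most $d$ in those of $\varphi$. For $V\subseteq E$ we regard $T(V)$ as a subspace of $T(E)$.

(2) A *$T$-object* of $E$ is a pair $(W,S)$, where $W$ is a subspace of $E$ and $S\in T(E/W)$.

(3) A *$T$-map* from $E'$ to $E$ is a pair $(\varphi,S_0)$ with $\varphi:E'\to E$ linear and injective and $S_0\in T(E)$. It sends the object $(W,S)$ of $E'$ to
$$(\varphi W,\ T(\bar\varphi)S+[S_0]).$$
Here $\bar\varphi:E'/W\to E/\varphi W$ is induced by $\varphi$, and $[S_0]$ is the image of $S_0$ in $T(E/\varphi W)$.

(4) $T$-maps compose by $(\varphi,S_0)(\psi,S_1)=(\varphi\psi,\ S_0+T(\varphi)S_1)$. This agrees with their action on objects.

**1.4 Remark:** Typically $T(E)$ is the space of homogeneous polynomials, or of multilinear forms of some symmetry type, on $E^*$. An object is then the subspace $W^\perp\subseteq E^*$, of codimension $\dim W$, together with a form on it. Put $V=\varphi E'$. The range of $(\varphi,S_0)$ consists of the objects with $W^\perp\supseteq V^\perp$ whose form differs from $S_0{\restriction}W^\perp$ by a form on $W^\perp/V^\perp$.

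**1.5 Claim:** For all $d,k,c$ there is $N$ as follows. Let $\Gamma$ be an abelian group, and for $i\in[k]$ and $\gamma\subseteq[N]$ let
$$P_i(\gamma)=\sum\{g_{i,u}:\emptyset\ne u\subseteq\gamma,\ |u|\le d\},\qquad g_{i,u}\in\Gamma .$$
Then for every $c$-colouring of $\Gamma$ there are $x\in\Gamma$ and $\gamma\ne\emptyset$ such that all the $x+P_i(\gamma)$ have the same colour.

*Proof:* Give $\eta\in[k]^{\mathcal M}$ the colour of $\sum_u g_{\eta(u),u}$. Apply 0.2(1) and let $x=\sum_{u\not\subseteq\gamma}g_{\rho(u),u}$. $\square_{1.5}$

## Section 2: Proof of the partition theorem in finite codimension

Fix $T$ as in 1.3. We first make the colour depend only on the Schubert cell of $W$, one coordinate at a time.

**2.1 Definition:** Fix a space $E_0$. For any $K$, let $\pi:E_0\oplus K\to E_0$ be the projection.

(1) For an object $(W,S)$ of $E_0\oplus K$ let $\pi_*(W,S)=(\pi W,T(\bar\pi)S)$, where $\bar\pi:(E_0\oplus K)/W\to E_0/\pi W$ is induced by $\pi$.

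(2) We say that $(W,S)$ *lies over* the object $o$ of $E_0$ if $W\cap K=0$ and $\pi_*(W,S)=o$.

(3) A $T$-map $(\varphi,S_0)$ from $E_0\oplus K'$ to $E_0\oplus K$ is *vertical* if $\pi\varphi=\pi$ and $T(\pi)S_0=0$.

Vertical maps are closed under composition, and they send objects lying over $o$ to objects lying over $o$.

**2.2 Claim:** Assume that

(a) $o=(W_0,R)$ is an object of $E_0$;

(b) $K'$ is a non-zero space and $c\ge1$.

**Then** there is $K\ne0$ such that, for every $c$-colouring of the objects of $E_0\oplus K$, some vertical map from $E_0\oplus K'$ sends all the objects lying over $o$ to objects of one colour.

*Proof:* Write $E_0=W_0\oplus D$ and regard $R$ as a member of $T(D)$. For any $K$ let
$$\Gamma(K)=\mathrm{Hom}(W_0,K)\times\ker\big(T(D\oplus K)\to T(D)\big).$$
Suppose $(W,S)$ lies over $o$. Then $W$ is the graph of some $\alpha:W_0\to K$, and the complement $D\oplus K$ of $W$ is identified with $(E_0\oplus K)/W$. Under this identification $S=R+\sigma$ with $\sigma$ in the kernel above. So the objects lying over $o$ correspond bijectively to the pairs $(\alpha,\sigma)\in\Gamma(K)$.

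Given an injective $\iota:K'\to K$ and $(\alpha_0,\sigma_0)\in\Gamma(K)$, define
$$\varphi(w+y+z)=w+y+\alpha_0w+\iota z\qquad(w\in W_0,\ y\in D,\ z\in K').$$
Then $(\varphi,\sigma_0)$ is vertical. On the objects lying over $o$ it acts by
$$(*)\qquad(\alpha,\sigma)\mapsto(\alpha_0,\sigma_0)+\big(\iota\alpha,\ T(1_D\oplus\iota)\sigma\big).$$

[Why? $\varphi$ takes the graph of $\alpha$ to the graph of $\alpha_0+\iota\alpha$. On $D\oplus K'$ it is $1_D\oplus\iota$, and $T(1_D\oplus\iota)$ fixes $R$.]

Take $N$ from 1.5 for $d$, $k=|\Gamma(K')|$ and $c$, and let $K=(K')^N$. For $\gamma\subseteq[N]$, let $\iota_\gamma z$ have $z$ in the coordinates from $\gamma$ and $0$ elsewhere. For each $(\alpha,\sigma)\in\Gamma(K')$ consider the map
$$\gamma\mapsto\big(\iota_\gamma\alpha,\ T(1_D\oplus\iota_\gamma)\sigma\big)\in\Gamma(K).$$
It is a polynomial of degree at most $d$ in the indicator of $\gamma$. It vanishes at $\emptyset$, because $1_D\oplus0$ factors through $D$. So these maps have the form required in 1.5, which supplies $(\alpha_0,\sigma_0)$ and $\gamma\ne\emptyset$. Now use $(*)$ with $\iota=\iota_\gamma$. $\square_{2.2}$

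**2.3 Claim:** For $W\subseteq\mathbb F^s$, let $J(W)$ be the set of positions of first non-zero coordinates of the non-zero members of $W$. So $|J(W)|=\dim W$. For all $s,c$ there is $N(s,c)$ as follows. For every $c$-colouring of the objects of $\mathbb F^{N(s,c)}$ there is a $T$-map from $\mathbb F^s$ under which the colour of the image of $(W,S)$ depends only on $J(W)$.

*Proof:* We use induction on $s$. For $s=0$ there is only one object.

For $s>0$ let $E_0$ have dimension $N(s-1,c^2)$, and list its objects as $o_1,\dots,o_r$. Let $K_0=\mathbb Fe$ be one-dimensional, and obtain $K_i$ from $o_i$ and $K_{i-1}$ by 2.2. Put $N(s,c)=\dim(E_0\oplus K_r)$.

Given a colouring, apply 2.2 for $i=r,\dots,1$, each time pulling the colouring back. We get a vertical map from $E_0\oplus\mathbb Fe$ under which, for each $o$, all the objects lying over $o$ have one colour $\chi_0(o)$.

If $e\in W$, then $\bar\pi$ is an isomorphism, so $(W,S)$ is determined by $o=\pi_*(W,S)$. Call its colour $\chi_1(o)$.

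Apply the induction hypothesis to $(\chi_0,\chi_1)$, obtaining $(\psi,S_1)$ from $\mathbb F^{s-1}$ to $E_0$. Consider the $T$-map $(\psi\oplus1,S_1)$ from $\mathbb F^{s-1}\oplus\mathbb Fe$ to $E_0\oplus\mathbb Fe$. It preserves the truth value of $e\in W$, and it satisfies $\pi_*\circ(\psi\oplus1,S_1)=(\psi,S_1)\circ\pi_*$. So the resulting colour of $(W,S)$ depends only on $J(\pi W)=J(W)\setminus\{s\}$ and on whether $e\in W$, that is, on whether $s\in J(W)$. $\square_{2.3}$

**2.4 Theorem:** For every polynomial functor $T$ and all $m,c$ there is $N$ as follows. For every $c$-colouring of the $T$-objects of $\mathbb F^N$ there is a $T$-map from $\mathbb F^m$ under which the colour of the image of $(W,S)$ depends only on $\dim W$.

*Proof:* For large $s$, Claim 2.3 reduces us to a colouring of the sets $J\subseteq[s]$. By Ramsey's theorem there is $I\subseteq[s]$ of size $m$ such that the colour of $J\subseteq I$ depends only on $|J|$. Embed $\mathbb F^m$, in order, on the coordinates from $I$. $\square_{2.4}$

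**2.5 Conclusion:** For all $m,c$ there is $N$ as follows. Let the Lagrangian subspaces of a non-degenerate alternating space of dimension $2N$ be $c$-coloured. Then there are an isotropic $U$ of dimension $N-m$ and a Lagrangian $x_0\supseteq U$ such that the colour of a Lagrangian $x\supseteq U$ depends only on $\dim(x\cap x_0)$.

*Proof:* Write the space as $E\oplus E^*$, and let $T(E)$ be the space of symmetric bilinear forms on $E^*$. The Lagrangians correspond bijectively to the objects $(W,S)$ by
$$x=\{(v,\xi):\xi\in W^\perp,\ \eta(v)=S(\xi,\eta)\text{ for all }\eta\in W^\perp\},$$
and $x\cap E=W$. Take $(\varphi,S_0)$ from 2.4, and let $V=\varphi\mathbb F^m$ and
$$U=\{(v,\xi):\xi\in V^\perp,\ \eta(v)=S_0(\xi,\eta)\text{ for all }\eta\in E^*\}.$$
By 1.4, the range of $(\varphi,S_0)$ consists exactly of the Lagrangians $x\supseteq U$. For these and $x_0=U\oplus V$ we have $x\cap x_0=U\oplus W$. $\square_{2.5}$

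## Section 3: Points of symplectic spaces

In this section $q$ is odd. A monochromatic affine subspace supplied by the Hales–Jewett theorem may be isotropic. We repair this by reversing the sign of the form in one coordinate, which the colouring must first be made unable to detect.

**3.1 Definition:** (1) Let $H=\mathbb F_{q^2}$ and $\bar x=x^q$. Fix $\delta\ne0$ with $\bar\delta=-\delta$, and put $\omega_H(x,y)=\delta(x\bar y-\bar xy)$. This is a non-degenerate alternating form over $\mathbb F$. Give $H^N$ the orthogonal sum of these forms.

(2) Let $\tau$ generate the group of elements of norm $1$, which has order $n=q+1$. Multiplication by $\tau$ preserves $\omega_H$, and conjugation multiplies it by $-1$. Moreover $\bar x$ lies in the $\tau$-orbit of $x$.

(3) An equivalence relation $\mathcal E$ on $H$ is *good* if for all $m,c$ there is $N$ as follows. For every $c$-colouring of $H^N$ there is an affine map $g:H^m\to H^N$, whose linear part is an embedding, such that the colour of $g(x_1,\dots,x_m)$ depends only on the $\mathcal E$-classes of $x_1,\dots,x_m$.

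**3.2 Claim:** The relation of lying in the same $\tau$-orbit is good.

*Proof:* Equality is good. So it suffices to prove the following step, and to repeat it until every orbit is a class.

$(*)$ Suppose $\mathcal E$ is good, one of its classes is $Y=\{z,\tau z,\dots,\tau^{r-1}z\}$ with $z\ne0$ and $1\le r<n$, and every other class is a singleton or a whole orbit. Then the relation obtained by adding $\tau^rz$ to $Y$ is good.

Given $m,c$, we may assume that we have a colouring of $H^{N'}$ which depends only on the $\mathcal E$-classes of the coordinates, with $N'$ as large as we wish. For $u\in H^s$ and an $s$-element set $P\subseteq[N']$, consider the word which carries $u$, in order, on $P$ and $z$ elsewhere. By Ramsey's theorem there is $Z\subseteq[N']$ of size $mn$ such that, for $P\subseteq Z$, the colour of this word depends only on $u$.

Let $g(x_1,\dots,x_m)$ be $z$ outside $Z$, and on $Z$ let it read
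$$x_1,\tau x_1,\dots,\tau^{n-1}x_1,\ \ \dots,\ \ x_m,\tau x_m,\dots,\tau^{n-1}x_m .$$
The linear part of $g$ multiplies the form by $n$, which equals $1$ in $\mathbb F$.

Replacing every letter from $Y$ by $z$ does not change the colour. So the colour of $g(x)$ depends only on the sequence of its letters outside $Y$. If $x_i=\tau^sz$ with $0\le s\le r$, then the $i$-th block contributes $\tau^rz,\dots,\tau^{n-1}z$ to this sequence, whatever $s$ is. If $x_i$ varies within an $\mathcal E$-class which is a whole orbit, then every letter stays in its $\mathcal E$-class. Changing one $x_i$ at a time proves $(*)$. $\square_{3.2}$

**3.3 Claim:** For all $m,c$ there is $N$ such that every $c$-colouring of $H^N$ is constant on a coset $e+V$, where $V$ is non-degenerate of dimension $2m$ and $e\notin V$.

*Proof:* We may ignore the demand $e\notin V$. Indeed, we can first find $V$ of dimension $2m+2$, and then pass to a coset, avoiding $0$, of a non-degenerate subspace of dimension $2m$.

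By 3.2 we may assume that we have a colouring of $H^{m'}$, with $m'$ large, which depends only on the orbits of the coordinates. The Hales–Jewett theorem for the alphabet $H$ gives disjoint non-empty sets $I_1,\dots,I_m\subseteq[m']$ and fixed letters outside them, such that putting $x_i$ on $I_i$ gives one colour for all $x_1,\dots,x_m$.

Whenever $p$ divides $|I_i|$, replace $x_i$ by $\bar x_i$ at one position of $I_i$. The colour is unchanged. The new parametrization is $\mathbb F$-affine, and its linear part pulls the form back to $\sum_i\lambda_i\omega_H(x_i,y_i)$. Here $\lambda_i=|I_i|$ if $p\nmid|I_i|$, and $\lambda_i=|I_i|-2$ otherwise. As $p$ is odd, each $\lambda_i$ is non-zero in $\mathbb F$. $\square_{3.3}$

**3.4 Theorem:** For odd $q$, the one-dimensional alternating space has Ramsey degree $1$.

*Proof:* Let $B$ have dimension $b\ge1$ and Gram matrix $\Omega$, and let $s=c(b-1)+1$. Let the one-dimensional subspaces of a sufficiently large non-degenerate space $V_0$ be $c$-coloured. Give each non-zero vector the colour of its span, and give $0$ any colour.

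Non-degenerate alternating spaces of equal dimension are isometric. So $s$ applications of 3.3 give non-degenerate spaces $V_0\supset V_1\supset\dots\supset V_s$ and vectors $e_i\in V_{i-1}\setminus V_i$ with $e_i+V_i$ monochromatic. Choose $i_1<\dots<i_b$ for which these cosets have the same colour.

We choose $u_k\in e_{i_k}+V_{i_k}$ for $k=b,\dots,1$, so that $\omega(u_k,u_l)=\Omega_{kl}$ for all $l>k$. This is possible because $u_{k+1},\dots,u_b$ are linearly independent members of the non-degenerate space $V_{i_k}$. Since $u_k\notin V_{i_k}$, independence is maintained.

The span of the $u_k$ is a copy of $B$. Each of its non-zero vectors is a multiple of a member of some $u_k+\langle u_l:l>k\rangle\subseteq e_{i_k}+V_{i_k}$. So it is monochromatic. $\square_{3.4}$

## Section 4: The main theorem

We now show that all the other Ramsey degrees are infinite. The $r$-th differences of an integer lift of a polynomial have valuation about $r/(p-1)$. This is the valuation of $r!$, and it just fails to make the lift analytic. A product structure in the form allows us to double this rate.

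**4.1 Definition:** Let $G$ be an $\mathbb F_p$-space, possibly infinite, and write $\Delta_hL(x)=L(x+h)-L(x)$. A function $L:G\to\mathbb Z$ has *level $d$* if
$$v_p\big(\Delta_{h_1}\cdots\Delta_{h_r}L(x)\big)\ge\frac{r-d}{p-1}$$
for all $r\ge0$ and $x,h_1,\dots,h_r\in G$.

**4.2 Claim:** If $\Phi:G\to\mathbb F_p$ is a polynomial of degree at most $d$ in the coordinates with respect to a basis, then some $L:G\to\mathbb Z$ of level $d$ reduces to $\Phi$ modulo $p$.

*Proof:* For $x\in\mathbb F_p$ let $|x|\in\{0,\dots,p-1\}$ be its representative. We first check that $|\cdot|$ has level $1$.

Let $\Delta=\Delta_1$. Each $\Delta_h=(1+\Delta)^{|h|}-1$ belongs to $\Delta\mathbb Z[\Delta]$, so it suffices to consider the powers $\Delta^r$. For $r\le1$ there is nothing to prove. For $2\le r\le p$ use $\Delta^2|\cdot|\equiv0\pmod p$. Finally, $(1+\Delta)^p=1$ gives $\Delta^p\in p\Delta\mathbb Z[\Delta]$. Hence $\Delta^r\in p\Delta^{r-p+1}\mathbb Z[\Delta]$ for $r>p$, and induction on $r$ applies.

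Next, levels add under multiplication. This follows by iterating
$$\Delta_h(LL')(x)=\Delta_hL(x)\,L'(x+h)+L(x)\,\Delta_hL'(x).$$
Also, level $d$ implies every higher level, and it is preserved by integer linear combinations.

Now obtain $L$ from $\Phi$ by choosing integer coefficients and replacing each coordinate $x_i$ by $|x_i|$. If $G$ is infinite, only finitely many monomials are involved in any one instance of 4.1. $\square_{4.2}$

**4.3 Claim:** For all $p,d,t$ there is $j\ge1$ as follows. Let $b_0,b_1,\dots$ be integers such that $p\nmid b_1$ and $v_p(b_r)\ge(2r-d)/(p-1)$ for all $r$. Then
$$g(k)=\sum_rb_r\binom kr$$
takes more than $t$ values modulo $p^j$ on $k\in\{0,p,2p,\dots,jp\}$.

*Proof:* Otherwise choose a counterexample $g_j$ for each $j$. Along a subsequence, every coefficient converges in $\mathbb Z_p$. The limits $b_r$ satisfy the same conditions. The corresponding function $g$ satisfies $g_j(k)\to g(k)$ for each natural number $k$.

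As $v_p(r!)\le r/(p-1)$, we have $v_p(b_r/r!)\ge(r-d)/(p-1)\to\infty$. So $g$ is given on $\mathbb Z_p$ by a power series whose coefficients tend to $0$. It is not constant, since $g(1)-g(0)=b_1$. By 0.2(2) it takes each value only finitely often.

Hence there are non-negative multiples $k_0,\dots,k_t$ of $p$ at which $g$ has distinct values. For large $j$ in the subsequence, all the $k_i$ are at most $jp$ and the $g_j(k_i)$ are distinct modulo $p^j$. This is a contradiction. $\square_{4.3}$

**4.4 Main Claim:** For all $p,d,t$ there are $n$ and $M$ with the following property. Assume that

(a) $L:G\to\mathbb Z$ has level $d$;

(b) $a,e_1,\dots,e_M,f_1,\dots,f_M\in G$;

(c) $L(a+e_X+f_Y)\equiv L(a)+|X\cap Y|\pmod p$ for all $X,Y\subseteq[M]$.

**Then** $L(a+e_X+f_Y)$ takes more than $t$ values modulo $n$ on the pairs $X,Y$ with $p$ dividing $|X\cap Y|$.

*Proof:* Take $j$ from 4.3 and let $n=p^j$. For $S,T\subseteq[M]$ put
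$$c(S,T)=\Big(\prod_{i\in S}\Delta_{e_i}\prod_{i\in T}\Delta_{f_i}\Big)L(a).$$
Then
$$(*)_1\qquad L(a+e_X+f_Y)=\sum_{S\subseteq X,\ T\subseteq Y}c(S,T),\qquad v_p(c(S,T))\ge\frac{|S|+|T|-d}{p-1}.$$

The *pattern* of $(S,T)$ is the word which records, for each member of $S\cup T$ in increasing order, whether it lies in $S$ only, in $T$ only, or in both. By $(*)_1$, $c(S,T)\equiv0\pmod n$ once $|S\cup T|\ge d+(p-1)j$. So only boundedly many patterns matter. If $M$ is large in terms of $p,d,j$, Ramsey's theorem gives $Z\subseteq[M]$ of size $jp(2n-1)$ such that

$(*)_2$ for $S,T\subseteq Z$, the residue of $c(S,T)$ modulo $n$ depends only on the pattern of $(S,T)$.

Cut $Z$ into consecutive intervals $I_1,\dots,I_{jp}$ of length $2n-1$. Let $E_s$ consist of the first $n$ members of $I_s$, and $F_s$ of the last $n$. So $|E_s\cap F_s|=1$. For $0\le k\le jp$ put
$$X_k=\bigcup_{s\le k}E_s,\qquad Y_k=\bigcup_{s\le k}F_s,\qquad g(k)=L(a+e_{X_k}+f_{Y_k}).$$
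Note that $|X_k\cap Y_k|=k$.

For $R\subseteq[jp]$, let $b(R)$ be the sum of $c(S,T)$ over those $S\subseteq X_{jp}$ and $T\subseteq Y_{jp}$ for which $\{s:(S\cup T)\cap I_s\ne\emptyset\}=R$. By $(*)_1$ we have $g(k)=\sum_{R\subseteq[k]}b(R)$. By $(*)_2$, the residue of $b(R)$ modulo $n$ depends only on $|R|$. The main point is:

$(*)_3$ for $r\le jp$, $b([r])$ is congruent modulo $n$ to an integer $b_r$ with $v_p(b_r)\ge(2r-d)/(p-1)$.

[Why? Group the terms of $b([r])$ according to the list of the patterns of $(S\cap I_s,T\cap I_s)$ for $s\in[r]$. By $(*)_2$, the terms in one group are congruent modulo $n$. Their number is the product, over $s$, of the number of ways to realize the $s$-th pattern with $S\cap I_s\subseteq E_s$ and $T\cap I_s\subseteq F_s$.

Suppose the $s$-th pattern has $|S\cap I_s|+|T\cap I_s|=1$. Then this factor is $|E_s|$ or $|F_s|$, that is, $n$. So the whole group contributes $0$ modulo $n$.

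In each remaining group, $|S\cap I_s|+|T\cap I_s|\ge2$ for all $s\in[r]$, so $|S|+|T|\ge2r$. Let $b_r$ be the sum of the terms in these groups, and use $(*)_1$.]

Put $b_r=0$ for $r>jp$. Then $g(k)\equiv\sum_rb_r\binom kr\pmod n$ for $k\le jp$. By clause (c), $b_1\equiv g(1)-g(0)\equiv1\pmod p$. By 4.3, $g$ takes more than $t$ values modulo $n$ on $\{0,p,\dots,jp\}$. $\square_{4.4}$

**4.5 Theorem:** Let $A$ be a non-zero formed space, of any of the kinds in 1.1. If $A$ is alternating and one-dimensional and $q$ is odd, then its Ramsey degree is $1$. In every other case its Ramsey degree is infinite.

*Proof:* The first assertion is 3.4. For the second, fix $t$. We find $B$ and $c$ such that every $C$ has a $c$-colouring of its copies of $A$ with more than $t$ colours in each copy of $B$.

CASE 1: $A$ is not a one-dimensional alternating space.

Let $d$ be the degree of the form for kind (a), and let $d=2$ for kinds (b) and (c). Take $n,M$ from 4.4 for $p$, $d$ and $t\,|\mathrm{GL}(A)|$. Fix a basis $a_1,a_2,\dots$ of $A$, with coordinates $x_1,x_2,\dots$. Fix also an $\mathbb F_p$-linear map $\ell:\mathbb F\to\mathbb F_p$ with $\ell(1)=1$.

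Let $B=A\oplus\langle u_1,\dots,u_M,w_1,\dots,w_M\rangle$. We define its form, linear maps $e_i,f_i:A\to B$, and, for any space $C$ of the same kind, a function $\Phi$ on $\mathrm{Hom}(A,C)$.

(a) Put
$$P_B\Big(x+\sum y_iu_i+\sum z_iw_i\Big)=P_A(x)+x_1^{d-2}\sum y_iz_i .$$
Let $e_i(x)=x_1u_i$, $f_i(x)=x_1w_i$ and $\Phi(\varphi)=\ell(P_C(\varphi a_1))$.

(b) Let $B$ be the orthogonal sum of $A$ and the planes $\langle u_i,w_i\rangle$. Here $h(u_i,u_i)=h(w_i,w_i)=0$ and $h(u_i,w_i)=\theta$, where $\theta+\bar\theta=1$. Let $e_i(x)=x_1u_i$, $f_i(x)=x_1w_i$ and $\Phi(\varphi)=\ell(h(\varphi a_1,\varphi a_1))$.

(c) Let $B$ be the orthogonal sum of $A$ and the planes $\langle u_i,w_i\rangle$, with $\omega(u_i,w_i)=1$. Let $e_i(x)=x_1u_i$, $f_i(x)=x_2w_i$ and $\Phi(\varphi)=\ell(\omega(\varphi a_1,\varphi a_2))$.

Let $\iota:A\to B$ be the inclusion and put $\varphi_{X,Y}=\iota+e_X+f_Y$. This map is injective. It pulls the form of $B$ back to the form of $A$ plus $|X\cap Y|$ times, respectively,
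$$x_1^d,\qquad x_1\overline{x'_1},\qquad x_1x_2'-x_2x_1'.$$
Therefore:

$(*)_1$ $\varphi_{X,Y}$ is an embedding whenever $p$ divides $|X\cap Y|$.

$(*)_2$ For every embedding $\psi:B\to C$ we have $\Phi(\psi\varphi_{X,Y})=\Phi(\psi\iota)+|X\cap Y|$.

Now let $C$ be given. The function $\Phi$ is a polynomial of degree at most $d$ on the $\mathbb F_p$-space $G=\mathrm{Hom}(A,C)$. Take $L$ from 4.2. Colour a copy $A'$ of $A$ in $C$ by the set
$$\{L(\varphi)\bmod n:\ \varphi\text{ is an embedding of }A\text{ with image }A'\}.$$
There are at most $c=2^n$ colours, and each is a set of size at most $|\mathrm{GL}(A)|$.

Let $\psi:B\to C$ be any embedding. By $(*)_2$, Claim 4.4 applies to $\psi\iota$, the $\psi e_i$ and the $\psi f_i$. By $(*)_1$, it shows that $L$ takes more than $t\,|\mathrm{GL}(A)|$ values modulo $n$ on embeddings of $A$ into $\psi B$. So more than $t$ colours occur in $\psi B$.

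CASE 2: $A$ is alternating and one-dimensional, and $q$ is even.

Apply Case 1 to the one-dimensional space $A'$ with the zero quadratic form. We get $B'$, the orthogonal sum of $A'$ and $M$ hyperbolic planes. Let $B$ be a non-degenerate alternating space of dimension $2M+4$.

Given $C$, choose a basis with Gram matrix $(\omega_{ik})$ and put $Q(x)=\sum_{i<k}\omega_{ik}x_ix_k$. This quadratic form polarizes to $\omega$. Colour the $Q$-singular one-dimensional subspaces as in Case 1, and give all the others one additional colour.

On any copy of $B$, the form $Q$ is non-degenerate of dimension $2M+4$. So its Witt index there is at least $M+1$, and the copy contains a copy of $B'$. Hence it receives more than $t$ colours. $\square_{4.5}$

**4.6 Conclusion:** Let $\mathfrak N$ be a countable $\omega$-categorical structure. Assume that $\mathfrak N$ interprets, with finitely many parameters, $\mathbb F_p$-spaces $U,U'$ and a bilinear map $\beta:U\times U'\to\mathbb F_p$ of infinite rank, each level set of $\beta$ being definable. **Then**

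(1) no $\omega$-categorical expansion of $\mathfrak N$ has an extremely amenable automorphism group;

(2) the universal minimal flow of $\mathrm{Aut}(\mathfrak N)$ is not metrizable.

In particular, this holds for the non-degenerate symplectic, orthogonal and unitary spaces of countably infinite dimension over any finite field.

*Proof:* Part (2) follows from (1) by 0.2(3). For the last sentence, compose the associated bilinear or Hermitian form with the trace to $\mathbb F_p$.

Suppose (1) fails, and let $\Gamma$ be the stabilizer of the parameters in the automorphism group of the expansion. By 0.2(4), $\Gamma$ is extremely amenable. It acts continuously and linearly on the discrete space $G=U\times U'$, and it preserves $\beta$. By $\omega$-categoricity it has finitely many orbits on $G$, say $t$.

Take $n,M$ from 4.4 for $p,2,t$. By 4.2, choose $L$ of level $2$ on $G$ which reduces to $\beta$, and let $\chi=L\bmod n$. The closure of the $\Gamma$-orbit of $\chi$ in $(\mathbb Z/n)^G$ is compact, so it contains a fixed point $\chi'$. This function is constant on orbits, so it takes at most $t$ values.

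As $\beta$ has infinite rank, there are $e_i\in U$ and $f_i\in U'$, for $i\in[M]$, with $\beta(e_i,f_k)=\delta_{ik}$. Choose $\gamma\in\Gamma$ such that $\chi\circ\gamma$ and $\chi'$ agree on the finite span of these vectors. Claim 4.4 applies to $a=0$, the $\gamma e_i$ and the $\gamma f_i$. So $\chi'$ takes more than $t$ values, a contradiction. $\square_{4.6}$

**4.7 Discussion:** Two questions remain.

(1) Is the $p$-adic lift the only obstruction for points? That is, does every finite colouring of the points of a large quadratic space become, on some large non-degenerate subspace, a function of a lift of the form modulo a power of $p$?

(2) What are the universal minimal flows of the groups in 4.6?

## References

[BL99] V. Bergelson and A. Leibman, Set-polynomials and polynomial extension of the Hales–Jewett theorem, Ann. of Math. 150 (1999) 33–75.

[BPT13] M. Bodirsky, M. Pinsker and T. Tsankov, Decidability of definability, J. Symbolic Logic 78 (2013) 1036–1054.

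[BR26] V. Bergelson and F. K. Richter, Van der Waerden's theorem on arithmetic progressions – a survey of some historical and modern developments, arXiv:2603.25922.

[EHN19] D. M. Evans, J. Hubička and J. Nešetřil, Automorphism groups and Ramsey properties of sparse graphs, Proc. London Math. Soc. 119 (2019) 515–546.

[GLR72] R. L. Graham, K. Leeb and B. L. Rothschild, Ramsey's theorem for a class of categories, Adv. Math. 8 (1972) 417–433.

[GRS90] R. L. Graham, B. L. Rothschild and J. H. Spencer, Ramsey Theory, 2nd ed., Wiley, 1990.

[KPT05] A. S. Kechris, V. G. Pestov and S. Todorcevic, Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups, Geom. Funct. Anal. 15 (2005) 106–189.

[Kr91] I. Kříž, Permutation groups in Euclidean Ramsey theory, Proc. Amer. Math. Soc. 112 (1991) 899–907.

[MNT16] J. Melleray, L. Nguyen Van Thé and T. Tsankov, Polish groups with metrizable universal minimal flows, Int. Math. Res. Not. (2016) 1285–1307.

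[Sh:679] S. Shelah, A partition theorem, arXiv:math/0003163.

[Sp79] J. H. Spencer, Ramsey's theorem for spaces, Trans. Amer. Math. Soc. 249 (1979) 363–371.

[St28] R. Strassmann, Über den Wertevorrat von Potenzreihen im Gebiet der p-adischen Zahlen, J. Reine Angew. Math. 159 (1928) 13–28.

[TZ12] T. Tao and T. Ziegler, The inverse conjecture for the Gowers norm over finite fields in low characteristic, Ann. Comb. 16 (2012) 121–188.

[Zu16] A. Zucker, Topological dynamics of automorphism groups, ultrafilter combinatorics, and the Generic Point Problem, Trans. Amer. Math. Soc. 368 (2016) 6715–6740.
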